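\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem}
\setlist[enumerate,1]{label=\normalfont(\roman*)}

\newtheorem{thmintro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CC}{\widehat{\mathbb{C}}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\area}{area}

\begin{document}

\title{Critical points of Green's functions on closed hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lin and Wang proved that the Green's function of a flat torus has at most five critical points. We solve the corresponding problem in every genus $g\ge2$: the Green's function of a closed hyperbolic surface has at most $10g-5$ critical points, and this number is attained. For a positive combination of Green's functions with $n$ poles, the maximum is $5(2g-2+n)$. The critical points are the fixed points of an equivariant anti-holomorphic map, and the Tischler graph of this map assigns a triangulation to every extremal configuration. For one pole, we show that each triangulation arises from exactly one critically fixed map. As a consequence, the extremal locus in moduli space has superexponentially many components.
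\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
This paper concerns the critical points of Green's functions on compact Riemann surfaces. Let $X$ be such a surface, with a conformal metric of constant curvature. The \emph{Green's function} with pole $p\in X$ is the solution $G_p$, of mean zero, of
\[
 -\Delta G_p=\delta_p-\frac1{\area(X)}.
\]
Its critical points are the equilibria in the field of a point charge in a uniform neutralizing background. Morse theory gives the number of saddles minus the number of minima, but it gives no upper bound for either. How many critical points can there be?

For flat tori, Lin and Wang \cite{LW} proved that there are three or five. Chen, Kuo, Lin, and Wang \cite{CKLW} showed that the tori with five critical points form a simply connected domain in moduli space. Bergweiler and Eremenko \cite{BE} found a dynamical proof of the Lin--Wang theorem. It uses the method of Khavinson and \'Swi\k{a}tek \cite{KS}, which also gives the sharp bound $5n-5$ for the number of images in a gravitational lens with $n\ge 2$ masses \cite{KN,Rhie}. Recent work treats tori with two poles \cite{CFLS} and multiple Green functions on tori \cite{CL}. All of these results are in genus at most one. For $g\ge2$, we know of no earlier upper bound in terms of the genus.

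We determine the maximum for all $g\geq2$ and any number of poles (Theorem~\ref{thm:a}), and describe the extremal configurations (Theorems~\ref{thm:b} and~\ref{thm:c}). Our guide is the classification of critically fixed anti-rational maps by Geyer and Hlushchanka \cite{GH}; see also \cite{LLM}. They compare the number of fixed internal rays with the Lefschetz count, and find that all fixed points lie on one invariant graph, the \emph{Tischler graph}, whose faces are reflected by the map. We carry this idea over to surfaces of higher genus. The number $10g-5$ then appears as the number of vertices plus the number of edges of a trivalent graph with one face.

\subsection{The number of critical points}
From now on, $X$ is a closed oriented hyperbolic surface of genus $g\ge2$. A \emph{potential with $n$ poles} is a function
\[
 G=m_1G_{p_1}+\dots+m_nG_{p_n},
\]
where $n\ge1$, the points $p_j\in X$ are distinct, and all $m_j>0$. Poles do not count as critical points, and we make no non-degeneracy assumption.

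\begin{thmintro}\label{thm:a}
A potential with $n$ poles on a closed hyperbolic surface of genus $g$ has at most $5(2g-2+n)$ critical points, of which at most $2(2g-2+n)$ are local minima. Both bounds are attained for all $g\ge2$ and $n\ge1$. In particular, the maximal number of critical points of a Green's function in genus $g$ is $10g-5$.
\end{thmintro}

For the upper bound, we associate with $G$ an anti-meromorphic map $F\colon\D\to\CC$ that commutes with the covering group and whose fixed points are the critical points of $G$. This map has infinite degree and a natural boundary. We show that it nevertheless has no asymptotic values in $\D$, so that the argument of \cite{KS,BE} can be applied.

\subsection{Classification of extremal configurations}
We call $G$ \emph{extremal} if it has $5(2g-2+n)$ critical points. A \emph{triangulation} is a decomposition of an oriented surface into triangles glued along their sides; loops and multiple edges are allowed, and isomorphisms preserve orientation.

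\begin{thmintro}\label{thm:b}
All critical points of an extremal potential are non-degenerate. Its minima are the vertices of a trivalent Tischler graph, which has one saddle on each edge and is dual to a triangulation of $X$ with vertices at the poles. Extremality is an open condition, and the isomorphism class of the triangulation is locally constant.
\end{thmintro}

A critical point is \emph{isotropic} if the Hessian there is a multiple of the metric. An extremal potential has only isotropic minima exactly when $F$ is critically fixed. Given a one-vertex triangulation $\tau$ in genus $g$, give each triangle the metric of the equilateral hyperbolic triangle with angles $2\pi/(12g-6)$. This defines a smooth hyperbolic surface $X_\tau$; we denote the vertex by $p_\tau$.

\begin{thmintro}\label{thm:c}
The assignment $\tau\mapsto(X_\tau,p_\tau)$ is a bijection between:
\begin{itemize}
\item the isomorphism classes of one-vertex triangulations in genus $g$;
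\item the points $(X,p)$ of the moduli space $\mathcal M_{g,1}$ for which $G_p$ has $4g-2$ isotropic minima.
\end{itemize}
Its inverse is given by the dual of the Tischler graph.
\end{thmintro}

\subsection{Applications}
In contrast with genus one, the extremal locus in $\mathcal M_{g,1}$ is disconnected for every $g\ge2$, and the number of its components grows superexponentially. Theorem~\ref{thm:c} also characterizes Bavard's surfaces of maximal injectivity radius \cite{Bavard} by their Green's functions, and Theorem~\ref{thm:a} bounds the number of local maxima of the Petersson norm of an automorphic form. See Section~\ref{sec:appl}.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} fixes notation. We construct $F$ in Section~\ref{sec:map} and prove the upper bounds in Section~\ref{sec:count}. Section~\ref{sec:tischler} introduces Tischler graphs and proves Theorem~\ref{thm:b}. Section~\ref{sec:schottky} proves Theorem~\ref{thm:c}, and Section~\ref{sec:poles} completes the proof of Theorem~\ref{thm:a}. Section~\ref{sec:appl} contains applications and examples.

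\section{Notation and preliminaries}\label{sec:prelim}

We write $\D$ for the unit disk and $\D^*=\CC\setminus\overline\D$. Both carry the hyperbolic metric $\rho=2|dz|/\bigl|1-|z|^2\bigr|$. We write $X=\D/\Gamma$ and use the same letter for a function on $X$ and its lift to $\D$. Throughout, $G$ is a potential with $n$ poles, and
\[
 \nu:=2g-2+n .
\]
After multiplying $G$ by a positive constant, we assume that $\Delta G=1$ away from the poles. To avoid confusion with the critical points of $G$, we refer to the critical points of $F$ as \emph{branch points}. Iterates are denoted by $F^j$.

We use the following facts about a holomorphic germ $\Phi$ fixing $0$; see \cite[\S\S8, 10]{Milnor}.
\begin{itemize}
\item If $0<|\Phi'(0)|<1$, there is a univalent map $\psi$ on a disk about $0$ with $\psi(0)=0$ and $\Phi(\psi(w))=\psi(\Phi'(0)w)$.
\item If $\Phi(z)=z+az^k+\cdots$ with $a\neq0$ and $k\ge2$, the \emph{attracting directions} are the unit vectors $u$ with $au^{k-1}<0$. The points whose orbits converge to $0$ from the direction $u$ form an open set. There is a univalent map $\psi$ from a right half-plane into this set with $\Phi(\psi(w))=\psi(w+1)$.
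\end{itemize}

We also use Teichm\"uller's theorem for closed surfaces of genus $g\ge 2$ with finitely many marked points \cite{Hubbard}. Each homotopy class of orientation-preserving homeomorphisms, relative to the marked points, contains a unique quasiconformal map of least dilatation. This map is conformal, or its Beltrami coefficient is $k\bar\omega/|\omega|$, where $0<k<1$ and $\omega\ne0$ is a meromorphic quadratic differential with at most simple poles.

\section{The anti-holomorphic map of a potential}\label{sec:map}

Since $\Delta=(1-|z|^2)^2\partial\bar\partial$, the function $G+\log(1-|z|^2)$ is harmonic away from the poles. Hence
\[
 h:=\partial G-\frac{\bar z}{1-|z|^2}
\]
is meromorphic in $\D$. Its poles are those of $G$; they are simple and have negative residues. We set
\[
 f:=\frac{h}{zh-1},\qquad F:=\bar f\colon\D\to\CC .
\]
Such expressions are classical in the theory of equivariant functions; see \cite{SS}. Substituting $h=-f/(1-zf)$ in the definition of $h$ gives
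\begin{equation}\label{eq:main}
 \frac{F(z)-z}{1-\bar zF(z)}=-(1-|z|^2)\,\bar\partial G(z).
\end{equation}
The modulus of the right-hand side is the hyperbolic norm $|\nabla G|$.

\begin{lemma}\label{lem:basic}\mbox{}
\begin{enumerate}
\item $F$ commutes with every isometry of $\D$ that preserves $G$, and in particular with $\Gamma$.
\item We have $F(z)\in\D$ if and only if $|\nabla G(z)|<1$. The solutions of $F(z)=z$ are the critical points of $G$, and the solutions of $F(z)=1/\bar z$ are the poles of $G$.
\item A fixed point of $F$ is attracting, repelling, or indifferent according as it is a non-degenerate minimum, a non-degenerate saddle, or a degenerate critical point of $G$. It is superattracting if and only if it is isotropic.
\item Modulo $\Gamma$ and counted with multiplicity, $F$ has exactly $2\nu$ branch points.
\end{enumerate}
\end{lemma}

\begin{proof}
Under an automorphism $\gamma$ of $\D$, the expression $(w-z)/(1-\bar zw)$ is multiplied by $\gamma'(z)/|\gamma'(z)|$. The right-hand side of \eqref{eq:main} transforms in the same way, and both sides are compatible with complex conjugation. This gives (i). Part (ii) is immediate from \eqref{eq:main}.

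For (iii), move the fixed point to $0$. Then $h(0)=0$, and
\[
 F(z)=-\overline{h'(0)}\,\bar z+O(|z|^2),\qquad G(z)=G(0)+|z|^2+\operatorname{Re}\bigl(h'(0)z^2\bigr)+O(|z|^3).
\]

For (iv), put
\[
 q:=h'+h^2=-\frac{f'}{(1-zf)^2}.
\]
The form $df\,dz/(1-zf)^2$ is $\Gamma$-invariant by (i), so $q\,dz^2$ is a meromorphic quadratic differential on $X$. Where $h$ has residue $-\mu$, the function $q$ has a double pole with leading coefficient $\mu+\mu^2>0$. So $q\,dz^2$ has $4g-4+2n=2\nu$ zeros. Away from the poles of $G$, the functions $h$ and $zh-1$ have no common zero and their Wronskian is $-q$, so the zeros of $q$ are the branch points there. At a pole $p$, which we may assume to be non-zero, we have $f'(p)=-(\mu+\mu^2)/(\mu p)^2\ne0$.
\end{proof}

The next lemma is a substitute for properness. The completeness argument in its proof is familiar from projective structures with Fuchsian holonomy \cite{Goldman,CDF}.

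\begin{lemma}\label{lem:cover}
Let $U$ be a domain in $\D$ or in $\D^*$, and let $U'$ be a component of $F^{-1}(U)$. Then $F\colon U'\to U$ is a surjective branched covering, possibly of infinite degree. If $U$ is simply connected and $U'$ contains at most one branch point, counted with multiplicity, then $U'$ is simply connected and the degree is at most $2$.
\end{lemma}

\begin{proof}
Let $\|q\|:=(1-|z|^2)^2|q|$. From \eqref{eq:main} and the identity $|1-\bar zw|^2-|w-z|^2=(1-|z|^2)(1-|w|^2)$ we obtain
\[
 F^*\rho=\frac{\|q\|}{\bigl|1-|\nabla G|^2\bigr|}\,\rho\ \ge\ s\rho,\qquad\text{where } s:=\frac{\|q\|}{1+|\nabla G|^2}.
\]
The function $s$ is $\Gamma$-invariant, and it extends continuously to the poles with positive values. On $X$ it has finitely many zeros.

Every path in $\D$ of finite $s\rho$-length converges in $\D$. Indeed, a non-convergent path has infinitely many disjoint subpaths of diameter at least $\varepsilon$, for some $\varepsilon>0$ that we may take smaller than the distance between any two zeros of $s$. Each subpath has length at least $\varepsilon/4$ outside the $\varepsilon/8$-neighborhood of the zeros, and there $s$ is bounded below.

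It follows that every geodesic segment in $\D$ or $\D^*$ can be lifted completely, starting from any preimage of its initial point. The branch values in $\D\cup\D^*$ form finitely many $\Gamma$-orbits, and so a closed discrete subset. Over the complement of this subset, $F$ is a covering. Over a small punctured disk about a branch value $w$, each component of the preimage contains a lift of a radius, and this lift converges to a preimage of $w$. The component is therefore a punctured neighborhood of that preimage. This proves the first claim.

The second claim is clear if $U'$ contains no branch point. If it contains one, with value $w$, then $U'\setminus F^{-1}(w)$ is a connected covering of $U\setminus\{w\}$. The fundamental group of $U\setminus\{w\}$ is generated by a small loop about $w$, so the degree is $2$ and $U'$ is a disk.
\end{proof}

\section{Counting fixed points}\label{sec:count}

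\begin{lemma}\label{lem:isolated}
The map $F^2$ is not the identity near any fixed point of $F$. In particular, $G$ has finitely many critical points on $X$.
\end{lemma}

\begin{proof}
Otherwise $F^2$ is the identity on a component $U$ of $F^{-1}(\D)$. Since $F(U)=\D$, we get $F(\D)=U\subset\D$. This is false at the poles. So the critical points are isolated, and they do not accumulate at the poles.
\end{proof}

For a fixed point $x\in\D$, let $\ind(x)$ be the index of $\nabla G$ at $x$. By \eqref{eq:main}, it is also the index of $z-F(z)$. Let $c(x)$ be the number of branch points, with multiplicity, whose orbits stay in $\D$ and converge to $x$. Since $\Gamma$ acts freely, no two of these branch points are equivalent under $\Gamma$. Summing over the critical points on $X$, we get
\begin{equation}\label{eq:budget}
 \sum_x c(x)\le2\nu .
\end{equation}

\begin{lemma}\label{lem:fatou}
Every fixed point satisfies $0\le 1+\ind(x)\le2c(x)$. The second inequality is strict if $x$ is indifferent.
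\end{lemma}

\begin{proof}
A repelling point has index $-1$. An attracting point has index $1$, and we claim that its immediate basin $B$ contains a branch point. If not, then $x$ is not superattracting, and $F^2\colon B\to B$ is a covering by Lemma~\ref{lem:cover}. Take the map $\psi$ of Section~\ref{sec:prelim} for $\Phi=F^2$. Lifting repeatedly by means of its functional equation extends $\psi$ to a non-constant holomorphic map $\C\to B\subset\D$. This contradicts Liouville's theorem.

Now let $x$ be indifferent. By Lemma~\ref{lem:isolated}, $F^2$ has an attracting direction $u$ at $x$. Let $\cB_u$ be the open set of points whose $F$-orbits stay in $\D$ and whose $F^2$-orbits converge to $x$ from the direction $u$. The same lifting argument shows that $\cB_u\cup F^{-1}(\cB_u)$ contains a branch point. Thus $c(x)\ge1$. It remains to show that $|\ind(x)|\le1$, and that $c(x)\ge2$ if $\ind(x)=1$.

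Choose coordinates with $x=0$ and $F(z)=\bar z+O(|z|^2)$. The function $\operatorname{Im}(z-F(z))=2\operatorname{Im}z+O(|z|^2)$ vanishes along an analytic curve $z(t)=t+O(t^2)$, with $t$ real. On this curve, $F(z)-z=bt^k+\cdots$ for some real $b\neq0$ and some $k\ge2$. So $\ind(x)$ is the index of $(t,y)\mapsto(-bt^k,y)$. It lies in $\{-1,0,1\}$, and it equals $1$ only if $k$ is odd and $b<0$. Along the curve we also have
\[
 F^2(z)-z=(1+o(1))\,\overline{(F(z)-z)}+(F(z)-z)=2bt^k+o(t^k),
\]
so $F^2(z)=z+2bz^k+\cdots$. If $\ind(x)=1$, then both $1$ and $-1$ are attracting directions, and $F$ preserves each of them. The disjoint sets $\cB_{\pm1}=F^{-1}(\cB_{\pm1})$ then both contain branch points.
\end{proof}

\begin{theorem}\label{thm:upper}
The potential $G$ has at most $5\nu$ critical points and at most $2\nu$ local minima. It is extremal if and only if it has $2\nu$ local minima. In that case, modulo $\Gamma$, the map $F$ has $2\nu$ attracting and $3\nu$ repelling fixed points. Each immediate basin contains one simple branch point, and there are no other branch points.
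\end{theorem}

\begin{proof}
Let $N$ be the number of critical points. The gradient has index $1$ at each pole, so $\sum_x\ind(x)=-\nu$ by the Poincar\'e--Hopf theorem. Lemma~\ref{lem:fatou} and \eqref{eq:budget} give
\[
 N-\nu=\sum_x\bigl(1+\ind(x)\bigr)\le2\sum_xc(x)\le4\nu .
\]
All terms of the first sum are non-negative, and each local minimum contributes $2$. So there are at most $2\nu$ local minima, and if there are $2\nu$, then $N=5\nu$. Conversely, if $N=5\nu$, then equality holds in \eqref{eq:budget} and $1+\ind(x)=2c(x)$ for every $x$. This excludes indifferent points and gives the remaining statements.
\end{proof}

\section{Extremal potentials and Tischler graphs}\label{sec:tischler}

In this section $G$ is extremal. We write $B_v$ for the immediate basin of an attracting fixed point $v\in\D$. All choices below are made $\Gamma$-equivariantly.

The basin $B_v$ is the increasing union of the components containing $v$ of the iterated preimages of a small disk about $v$. These components are simply connected by Lemma~\ref{lem:cover}, and hence so is $B_v$. Thus $F|_{B_v}$ is conformally conjugate to an anti-holomorphic Blaschke product of degree $2$ fixing $0$. By the Schwarz lemma, there is a smooth closed disk $D_v\subset B_v$ whose interior contains $v$, the branch point, and $F(D_v)$. Its preimage $D_v'$ in $B_v$ is a closed disk containing $D_v$ in its interior.

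Choose a diffeomorphism from $D_v'\setminus\operatorname{int}D_v$ onto $\{1/4\le|w|\le1/2\}$ that conjugates $F$ to $\bar w^2$ on the boundary. By repeated lifting, it extends to a piecewise smooth coordinate
\begin{equation}\label{eq:coord}
 w\colon B_v\setminus D_v\to\{1/4<|w|<1\}
\end{equation}
in which $F$ is $w\mapsto\bar w^2$ outside $D_v'$. The three arcs on which $w^3>0$ are the \emph{fixed rays} of $v$. Each ray $R$ satisfies $F(R)\subset R\cup D_v$. If $v$ is superattracting, we take $w$ to be the B\"ottcher coordinate, and the rays then extend to $v$.

\begin{lemma}\label{lem:rays}
Every fixed ray lands at a repelling fixed point in $\D$, and exactly two rays land at each repelling fixed point.
\end{lemma}

\begin{proof}
Let $W:=\D\setminus\bigcup_vD_v$. This domain contains no branch value, so $F$ is a covering from each component of $W':=F^{-1}(W)$ onto $W$. Remove slightly larger disks, contained in the interiors of the $D_v'$, to get a domain $W''$ with $\overline{W'}\cap\D\subset W''\subsetneq W$. The ratio of the hyperbolic metrics of $W''$ and $W$ is continuous, $\Gamma$-invariant, and greater than $1$. By compactness of $X$, it is at least some $\lambda>1$ on $W'$. Hence $F$ expands the hyperbolic metric of $W$ by at least $\lambda$ on $W'$.

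Apart from an initial segment, a ray is a concatenation of successive pullbacks of one compact arc in $W$. It therefore has finite length in $\D$. Its endpoint is a fixed point outside the disks $D_v$, and so it is repelling.

The rest is the counting argument of \cite{GH}. The rays landing at a repelling point are disjoint, and $F$ preserves the germ of each while reversing their cyclic order. So there are at most two of them. Modulo $\Gamma$ there are $6\nu$ rays and $3\nu$ repelling points, so there are exactly two.
\end{proof}

\begin{definition}
Extend the three rays of each $v$ to $v$ by disjoint arcs in $D_v$. Together with the landing points, the extended rays project to a trivalent graph $T$ embedded in $X$, the \emph{Tischler graph} of $G$. Its vertices are the $2\nu$ minima, and each of its $3\nu$ edges contains one saddle.
\end{definition}

In positive genus, we must rule out faces that contain non-contractible curves. We use the following lemma.

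\begin{lemma}\label{lem:steep}
Every component $Y$ of $F^{-1}(\D^*)$ is mapped bijectively onto $\D^*$ and contains a pole of $G$.
\end{lemma}

\begin{proof}
All branch points lie in $F^{-1}(\D)$, so the first claim follows from Lemma~\ref{lem:cover}. The holomorphic map $\phi(z):=(F|_Y)^{-1}(1/\bar z)$ sends $\D$ onto $Y\subsetneq\D$, so it strictly decreases hyperbolic distances. It commutes with the stabilizer of $Y$ in $\Gamma$. This stabilizer is trivial, because a non-trivial element of $\Gamma$ attains its minimal displacement on its axis.

Since $F$ has no branch points over $\partial\D$, the set $\{|\nabla G|\ge1\}$, with the poles included, is a compact bordered subsurface of $X$. The closure of $Y$ in $\D$ is a component of its lift with trivial stabilizer, and so it is compact. Therefore $\phi$ has a fixed point. It is a pole by Lemma~\ref{lem:basic}(ii).
\end{proof}

\begin{theorem}\label{thm:faces}
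Every face of $T$ is a disk containing exactly one pole.
\end{theorem}

\begin{proof}
Let $K\subset\D$ be the union of the disks $D_v$, the rays, and their landing points. Then $K\subset F^{-1}(\D)$, and the faces of $T$ correspond to the components of $(\D\setminus K)/\Gamma$. Their Euler characteristics add up to $(2-2g)-(2\nu-3\nu)=n$. So it suffices to show that every component that is a disk or an annulus contains a pole.

Suppose one does not, and let $A\subset\D$ be a lift of it. By Lemma~\ref{lem:steep}, each component of $\{|\nabla G|\ge1\}$ contains a pole, and it is disjoint from $K$. So $|\nabla G|<1$ on the compact closure of the projection of $A$. By \eqref{eq:main}, $F$ moves the points of $A$ by a bounded hyperbolic distance.

Let $K_A$ be the union of the edges of $K$ on $\partial A$ and the disks at their ends. Then $\partial A\cap\D\subset K_A$ and $F(K_A)\subset K_A$. Let $U\ne A$ be a component of $\D\setminus K_A$. It borders an edge of $K_A$ that has $A$ on its other side. Near the repelling point of this edge, $F$ exchanges the two sides. So some component $U'$ of $F^{-1}(U)$ meets $A$. Since $U'$ is disjoint from $K_A$, we have $U'\subset A$, and thus $U\subset F(A)$ by Lemma~\ref{lem:cover}.

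Hence $\D=A\cup K_A\cup F(A)$ lies within a bounded distance of $A$. But the stabilizer of $A$ is trivial or cyclic, so $A$ lies within a bounded distance of a point or a geodesic. This is a contradiction.
\end{proof}

Thus $T$ is dual to a triangulation whose vertex set is the set $P$ of poles, and $T$ is a deformation retract of $X\setminus P$. The following result completes the proof of Theorem~\ref{thm:b}.

\begin{proposition}\label{prop:stable}
The isomorphism class of this triangulation is independent of our choices. After a sufficiently small change of $X$, the $p_j$, and the $m_j$, the potential is still extremal and has an isomorphic triangulation.
\end{proposition}

\begin{proof}
Call a piecewise smooth path $r\colon[0,\infty)\to B_v$ \emph{invariant} if $F(r(t+1))=r(t)$ and $r$ converges to a repelling fixed point $x$. For large $t$, a continuous argument $\theta(t)$ of $r(t)$ in the coordinate \eqref{eq:coord} satisfies $\theta(t+1)=-\theta(t)/2+\pi j$ for some integer $j$. So $\theta(t)\to2\pi j/3$, which is the argument of a fixed ray $R$. For $t=t_0,t_0+1,\dots$, the circular arcs from $r(t)$ to $R$ are successive pullbacks of one another, so their lengths in $\D$ tend to zero. Thus $R$ lands at $x$. Moreover, $r$, preceded by a path from $v$ in $B_v$, projects to a path homotopic in $X\setminus P$ to the half-edge of $T$ given by $R$. The homotopy classes of the half-edges are therefore determined by $G$.

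Now perturb the data. Non-degenerate critical points persist, so the new potential is extremal. Its map $\tilde F$ is locally uniformly close to $F$, and compact subsets of $B_v$ lie in the corresponding immediate basin of $\tilde F$. Parametrize a fixed ray as an invariant path $r$, and choose $t_0$ so that $r([t_0,\infty))$ lies in a small disk about the landing point. Join $\tilde F(r(t_0+1))$ to $r(t_0+1)$ by a path close to $r([t_0,t_0+1])$. Pull this path back repeatedly by the inverse branch of $\tilde F$ that fixes the perturbed repelling point. The result is an invariant path for $\tilde F$ close to the tail of $r$.

So the homotopy class of each half-edge persists. The three classes at a vertex are distinct, so they account for all half-edges of the new graph at the corresponding vertex. Finally, these classes determine the cyclically reduced edge path around each pole, and hence the oriented triangulation.
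\end{proof}

\section{Triangulations and Schottky maps}\label{sec:schottky}

In this section $n=1$, so that $2\nu=4g-2$. We call $(X,p)$ \emph{critically fixed extremal} if $G_p$ has $4g-2$ isotropic minima. In this case $G_p$ is extremal, and the branch points of $F$ are the vertices of the lifted Tischler graph. With the B\"ottcher coordinate as our choice of $w$, the map $F$ sends each edge homeomorphically onto itself.

\subsection{Realizability of triangulations}

\begin{lemma}\label{lem:symmetry}
Suppose $\Gamma$ preserves a tiling of $\D$ by regular polygons, and the lifts of $p$ are exactly the centers of the tiles. Then $G_p$ is invariant under the full symmetry group of the tiling.
\end{lemma}

\begin{proof}
This group is generated by reflections and contains $\Gamma$ with finite index. Let $\sigma$ be one of its reflections. The singularities of $G_p\circ\sigma-G_p$ cancel, so this function is harmonic on $\D$. It is invariant under the cocompact group $\Gamma\cap\sigma\Gamma\sigma$, and so it is constant. It vanishes on the mirror of $\sigma$.
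\end{proof}

Note that these symmetries need not descend to $X$.

\begin{proposition}\label{prop:realize}
For every one-vertex triangulation $\tau$, the pair $(X_\tau,p_\tau)$ is critically fixed extremal, and its Tischler graph is dual to $\tau$.
\end{proposition}

\begin{proof}
The dual graph of $\tau$ lifts to a tiling by regular $(12g-6)$-gons, to which Lemma~\ref{lem:symmetry} applies. At the center $v$ of each of the $4g-2$ triangles, $G$ has a rotational symmetry of order $3$. So $v$ is an isotropic critical point, and it is a minimum because $\Delta G>0$.

The three reflections of the tiling that fix $v$ commute with $F$. In the B\"ottcher coordinate they are the maps $w\mapsto\eta\bar w$ with $\eta^3=1$, so each fixed ray lies on a mirror. A mirror through $v$ leaves the triangle through a pole in one direction, and through the midpoint of a side in the other. This midpoint is a critical point by symmetry, and the $6g-3$ midpoints account for all saddles. A ray contains neither a pole nor a saddle, so it is the segment from $v$ to a midpoint.
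\end{proof}

This proves the sharpness in Theorem~\ref{thm:a} for $n=1$.

\subsection{Uniqueness of Schottky models}
We first show that $F$ is an equivariant version of a \emph{Schottky map} in the sense of \cite{GH}.

\begin{lemma}\label{lem:schottky}
Let $(X,p)$ be critically fixed extremal. Then every face $A$ of the lifted Tischler graph is a Jordan domain, and $F$ maps $A$ anti-conformally onto $\CC\setminus\overline A$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:faces}, a homeomorphism takes $X$ to some $X_\tau$ and $T$ to the dual graph of $\tau$. So $A$ is a relatively compact Jordan domain in $\D$. The map $F$ reverses orientation in $A$ and restricts to an orientation-preserving homeomorphism of $\partial A$. By the argument principle, there is an integer $k\ge0$ such that points of $A$ have $k$ preimages in $A$, and points outside $\overline A$ have $k+1$. Since $A$ contains only one pole, Lemma~\ref{lem:steep} shows that points of $\D^*$ have one preimage in $A$. Hence $k=0$. As $F$ is open, no point of $A$ is mapped to $\partial A$.
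\end{proof}

The next proof adapts the uniqueness argument in Thurston's theorem \cite{DH}.

\begin{proposition}\label{prop:unique}
Two critically fixed extremal pairs $(X,p)$ and $(X',p')$ with isomorphic triangulations are conformally equivalent.
\end{proposition}

\begin{proof}
Let $F$ and $F'$ be the associated maps, and let $V,V'\subset\D$ be their sets of branch points. Choose an orientation-preserving homeomorphism $X\to X'$ that matches the Tischler graphs, and lift it to a homeomorphism $\phi_0$ of $\D$. We extend all such lifts to $\partial\D$ by continuity, and then to $\CC$ by reflection.

For each face $A$ with image $A'=\phi_0(A)$, Lemma~\ref{lem:schottky} allows us to define $\psi_0:=(F'|_{\overline{A'}})^{-1}\circ\phi_0\circ F$ on $\overline A$. These maps fit together to an equivariant homeomorphism of $\D$. It agrees with $\phi_0$ on $V$, and it sends every edge and every face to the same image as $\phi_0$ does. So $\psi_0$ and $\phi_0$ are equivariantly homotopic relative to $V$.

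Let $\phi_t$, $t\in[0,1]$, be an equivariant isotopy relative to $V$ from $\phi_0$ to the lift $\phi_1$ of the map of least dilatation. For $z\in\D$, the path $t\mapsto\phi_t(F(z))$ is constant or avoids $V'\cup\partial\D$. By Lemma~\ref{lem:cover}, it has a unique lift $t\mapsto\psi_t(z)$ under $F'$ that starts at $\psi_0(z)$. The map $(t,z)\mapsto\psi_t(z)$ is continuous. Away from $F^{-1}(V\cup\partial\D)$ this is homotopy lifting. Near a point $z_0$ of that set, the paths stay in a small disk about $\phi_0(F(z_0))$, so their lifts stay near $\psi_0(z_0)$.

We obtain an equivariant map $\psi_1$ with $F'\circ\psi_1=\phi_1\circ F$. Since $\psi_1^{-1}(V')=V$ and all branch points are simple, $\psi_1$ is a local homeomorphism. It induces a map $X\to X'$ of degree one, so it is a homeomorphism. It is equivariantly homotopic to $\phi_1$ relative to $V$, and its dilatation is at most that of $\phi_1$. By Teichm\"uller's theorem, $\psi_1=\phi_1$, that is,
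\[
 F'\circ\phi_1=\phi_1\circ F .
\]

Suppose $\phi_1$ is not conformal, and let $\omega(w)\,dw^2$ be its quadratic differential in the B\"ottcher coordinate at a point of $V$. Comparing Beltrami coefficients, we see that $\omega(w)$ and $4w^2\,\overline{\omega(\bar w^2)}$ have the same argument. Their quotient is then constant, so the order $\ell$ of $\omega$ at $0$ satisfies $\ell=2\ell+2$. This is impossible, since $\ell\ge-1$. Hence $\phi_1$ is a M\"obius transformation. It sends poles to poles by Lemma~\ref{lem:basic}(ii).
\end{proof}

Propositions~\ref{prop:stable}, \ref{prop:realize}, and~\ref{prop:unique} together establish Theorem~\ref{thm:c}.

\section{Extremal potentials with several poles}\label{sec:poles}

We now increase the number of poles. Adding small masses at symmetric points is an idea from gravitational lensing, due to Rhie \cite{Rhie}; see also \cite{SLL}. Adding a single pole uses up the symmetric point. Part (ii) of the next lemma keeps that point available, so it can be repeated.

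\begin{lemma}\label{lem:add}
Let $\sigma$ be a conformal automorphism of $X$ of order $3$, and let $G$ be a $\sigma$-invariant extremal potential. Suppose $v$ is a fixed point of $\sigma$ that is not a pole. Then we can obtain another $\sigma$-invariant extremal potential by adding
\begin{enumerate}
\item one pole at $v$, or
\item three poles arbitrarily close to $v$ and different from $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Place $v$ at $0$, so that $\sigma$ is a rotation. Every $\sigma$-invariant potential without a pole at $v$ has an isotropic minimum there. In particular, $G(z)=G(0)+|z|^2+O(|z|^3)$. For small $\varepsilon>0$ and $|a|\le a_0<1$, consider the $\sigma$-invariant potential
\[
 G^a:=G+2\pi\varepsilon^2\sum_{\xi^3=a}G_{\varepsilon\xi},
\]
where roots are counted with multiplicity. The function $2\pi G_w(z)+\log|z-w|$ is continuous in $(z,w)$ near $(0,0)$. So there are constants $C_\varepsilon$ such that, as $\varepsilon\to0$,
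\[
 \varepsilon^{-2}G^a(\varepsilon\zeta)-C_\varepsilon\ \longrightarrow\ u_a(\zeta):=|\zeta|^2-\log|\zeta^3-a|,
\]
uniformly for $|a|\le a_0$ and $\zeta$ in the annulus $Z:=\{1\le|\zeta|\le2\}$.

The function $u_0$ is minimal on the circle $|\zeta|^2=3/2$. Fix $a_0>0$ so small that each $u_a$ attains its minimum over $Z$ only in the interior. For $a\neq0$, every minimizer of $u_a$ satisfies $\zeta^3/a<0$. We can therefore fix $\varepsilon$ so small that the following hold for all $|a|\le a_0$:
\begin{itemize}
\item the minimizers of $G^a(\varepsilon\zeta)$ over $Z$ lie in the interior of $Z$;
\item if $|a|=a_0$, none of them satisfies $\zeta^3/a>0$;
\item $G^a$ has a local minimum near each of the $2\nu-1$ minima of $G$ other than $v$.
\end{itemize}
The minimizers in $Z$ form $\sigma$-orbits of three points each. Thus $G^0$ has $n+1$ poles and at least $2\nu+2$ local minima. It is extremal by Theorem~\ref{thm:upper}, which proves (i). The same theorem shows that $G^0$ has only one orbit of minimizers in $Z$.

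Suppose there were only one orbit for every $|a|\le a_0$. Then the value of $\zeta^3$ on this orbit would be a continuous, nowhere vanishing function of $a$. By the second condition it would have winding number $1$ along $|a|=a_0$, which is impossible. So for some $a\neq0$ there are at least six minimizers. Counting $v$ as well, $G^a$ has at least $2\nu+6$ local minima. It has $n+3$ poles, so it is extremal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:a}]
The bounds are given by Theorem~\ref{thm:upper}. To attain them, choose distinct points $b_0,\dots,b_g\in\C$. Draw $g+1$ loops based at $\infty$ that bound disjoint monogons, each containing one $b_j$, and triangulate the remaining $(g+1)$-gon by diagonals. Choose $e_j\in\{1,2\}$ whose sum is not divisible by $3$. The cyclic triple cover
\[
 y^3=(x-b_0)^{e_0}\cdots(x-b_g)^{e_g}
\]
is totally ramified over the $b_j$ and over $\infty$, so it has genus $g$. Our cell decomposition lifts to a one-vertex triangulation $\tau$, in which each monogon lifts to a single triangle.

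The deck group induces an isometry $\sigma$ of $X_\tau$ of order $3$. It fixes $p_\tau$ and the centers $v_0,\dots,v_g$ of these $g+1\ge3$ triangles. The potential $G_{p_\tau}$ is $\sigma$-invariant, and it is extremal by Proposition~\ref{prop:realize}. Write $n=1+3k+r$ with $r\in\{0,1,2\}$. Apply Lemma~\ref{lem:add}(ii) $k$ times at $v_0$, and Lemma~\ref{lem:add}(i) at $r$ of the points $v_1,v_2$. The result is an extremal potential with $n$ poles.
\end{proof}

\section{Applications and examples}\label{sec:appl}

\subsection{The extremal locus}
Let $\mathcal E_g\subset\mathcal M_{g,1}$ be the set of pairs $(X,p)$ for which $G_p$ has $10g-5$ critical points.

\begin{corollary}
For $g\ge2$, the set $\mathcal E_g$ is open and has at least
\[
 \frac{2\,(6g-5)!}{12^g\,g!\,(3g-3)!}
\]
components. It has at least $9$ components for $g=2$, and at least $1726$ for $g=3$.
\end{corollary}

\begin{proof}
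By Theorems~\ref{thm:b} and~\ref{thm:c}, the triangulation is a locally constant function on $\mathcal E_g$ that takes every possible value. The displayed expression is the number of one-vertex triangulations in genus $g$, each weighted by the reciprocal of the order of its automorphism group. The unweighted numbers for $g=2,3$ are $9$ and $1726$; see \cite{BV}.
\end{proof}

\begin{remark}
We have not shown that each triangulation corresponds to only one component of $\mathcal E_g$. Nor have we determined which numbers below $10g-5$ occur as the number of critical points.
\end{remark}

\subsection{Maximal embedded disks}
Bavard \cite{Bavard} proved that the radius $R$ of an embedded disk in a closed hyperbolic surface of genus $g$ satisfies $\cosh R\le1/\bigl(2\sin\frac{\pi}{12g-6}\bigr)$. A disk centered at $p$ attains this bound exactly when the Dirichlet domain of $p$ is a regular $(12g-6)$-gon with angles $2\pi/3$, that is, when $(X,p)=(X_\tau,p_\tau)$ for some $\tau$. Theorem~\ref{thm:c} therefore gives the following.

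\begin{corollary}
The injectivity radius of $X$ at $p$ is the largest possible in genus $g$ if and only if $G_p$ has $4g-2$ isotropic minima.
\end{corollary}

\subsection{Automorphic forms}
Let $\omega\neq0$ be a holomorphic $k$-differential on $X$, where $k\ge1$, with $n$ distinct zeros, and let $\|\omega\|$ be its pointwise Petersson norm. Up to an additive constant, $-\log\|\omega\|$ is a potential with poles at these zeros. By Theorem~\ref{thm:a}, $\|\omega\|$ has at most $4g-4+2n$ local maxima, whatever the weight and the multiplicities of the zeros. For a holomorphic $1$-form this number is at most $8g-8$.

\subsection{Regular polygons}
Suppose $X$ is glued from a regular polygon with center $p$ and angles $2\pi/d$, where $d\ge3$. The sides form a graph on $X$ with $V$ vertices and $E$ edges, where $E-V=\nu$ and $(d-2)V=2\nu$. By Lemma~\ref{lem:symmetry}, $F$ commutes with the rotation of order $d$ about each vertex. So each vertex is a fixed branch point of multiplicity at least $d-2$. This accounts for all branch points, and by Lemma~\ref{lem:fatou} all other fixed points are repelling. Hence the critical points of $G_p$ are exactly the $V$ vertices and the $E$ midpoints of the edges. In genus $2$, the regular polygons with $8$, $10$, $12$, and $18$ sides give Green's functions with exactly $5$, $7$, $9$, and $15$ critical points.

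\begin{thebibliography}{CKLW18}

\bibitem[BV02]{BV} R.~Bacher and A.~Vdovina, \emph{Counting 1-vertex triangulations of oriented surfaces}, Discrete Math. \textbf{246} (2002), 13--27.

\bibitem[Bav96]{Bavard} C.~Bavard, \emph{Disques extr\'emaux et surfaces modulaires}, Ann. Fac. Sci. Toulouse Math. (6) \textbf{5} (1996), 191--202.

\bibitem[BE16]{BE} W.~Bergweiler and A.~Eremenko, \emph{Green's function and anti-holomorphic dynamics on a torus}, Proc. Amer. Math. Soc. \textbf{144} (2016), 2911--2922.

\bibitem[CDF14]{CDF} G.~Calsamiglia, B.~Deroin, and S.~Francaviglia, \emph{Branched projective structures with Fuchsian holonomy}, Geom. Topol. \textbf{18} (2014), 379--446.

\bibitem[CFLS26]{CFLS} Z.~Chen, E.~Fu, C.-S. Lin, and Z.~Song, \emph{Geometric analysis on rhombus torus: Green function with two singularities}, arXiv:2607.13392.

\bibitem[CKLW18]{CKLW} Z.~Chen, T.-J. Kuo, C.-S. Lin, and C.-L. Wang, \emph{Green function, Painlev\'e VI equation, and Eisenstein series of weight one}, J. Differential Geom. \textbf{108} (2018), 185--241.

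\bibitem[CL26]{CL} Z.~Chen and C.-S. Lin, \emph{Structure of critical points of multiple Green functions on flat torus and applications}, arXiv:2610.07830.

\bibitem[DH93]{DH} A.~Douady and J.~H. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. \textbf{171} (1993), 263--297.

\bibitem[GH20]{GH} L.~Geyer and M.~Hlushchanka, \emph{Classification of critically fixed anti-Thurston maps}, arXiv:2006.10788.

\bibitem[Gol87]{Goldman} W.~M. Goldman, \emph{Projective structures with Fuchsian holonomy}, J. Differential Geom. \textbf{25} (1987), 297--326.

\bibitem[Hub06]{Hubbard} J.~H. Hubbard, \emph{Teichm\"uller theory and applications to geometry, topology, and dynamics}, Vol.~1, Matrix Editions, 2006.

\bibitem[KN06]{KN} D.~Khavinson and G.~Neumann, \emph{On the number of zeros of certain rational harmonic functions}, Proc. Amer. Math. Soc. \textbf{134} (2006), 1077--1085.

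\bibitem[K\'S03]{KS} D.~Khavinson and G.~\'Swi\k{a}tek, \emph{On the number of zeros of certain harmonic polynomials}, Proc. Amer. Math. Soc. \textbf{131} (2003), 409--414.

\bibitem[LW10]{LW} C.-S. Lin and C.-L. Wang, \emph{Elliptic functions, Green functions and the mean field equations on tori}, Ann. of Math. (2) \textbf{172} (2010), 911--954.

\bibitem[LLM22]{LLM} R.~Lodge, Y.~Luo, and S.~Mukherjee, \emph{Circle packings, kissing reflection groups and critically fixed anti-rational maps}, Forum Math. Sigma \textbf{10} (2022), e3.

\bibitem[Mil06]{Milnor} J.~Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Princeton University Press, 2006.

\bibitem[Rhi03]{Rhie} S.~H. Rhie, \emph{$n$-point gravitational lenses with $5(n-1)$ images}, arXiv:astro-ph/0305166.

\bibitem[SS12]{SS} A.~Sebbar and A.~Sebbar, \emph{Equivariant functions and integrals of elliptic functions}, Geom. Dedicata \textbf{160} (2012), 373--414.

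\bibitem[SLL15]{SLL} O.~S\`ete, R.~Luce, and J.~Liesen, \emph{Perturbing rational harmonic functions by poles}, Comput. Methods Funct. Theory \textbf{15} (2015), 9--35.

\end{thebibliography}

\end{document}
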